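# Exponential decay of correlations for a gas of $N$ hard particles in a Sinai billiard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exponential decay of correlations for the Hamiltonian flow of any number of elastically colliding hard particles in a dilute finite horizon Lorentz table. The particles are small convex bodies of generic shapes, which translate without rotating. No assumption is made on hyperbolicity, ergodicity or complexity. It follows that the particles converge jointly to a nondegenerate Brownian motion.

## 1. Introduction and statement of results

Sinai introduced dispersing billiards as a step towards the statistical mechanics of colliding particles. For one particle in the plane, the quantitative theory is well understood. Young [Y] proved exponential mixing of the finite horizon collision map, and Baladi, Demers and Liverani [BDL] proved it for the flow. In higher dimension, Bálint and Tóth [BT] treated the map under a complexity hypothesis. Canestrari, Chen and Liverani [CCL] recently removed that hypothesis for disjoint spheres in dimension three. These results concern one particle among strictly convex obstacles; see the surveys [DL, Sz].

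For many interacting particles there is a deep qualitative theory, which led to the ergodicity of hard balls [SC, KSS, SS, Si]. We know of no published exponential mixing or central limit theorem for such a gas with three or more particles, or for two colliding particles among scatterers. There are two obstacles. Hyperbolicity is not uniform, since groups of particles can avoid each other and a particle can be arbitrarily slow. Moreover, simultaneous collisions are true discontinuities of the flow, and no useful bound on their complexity is known.

We prove exponential mixing for every number of particles. The table is assumed dilute and the shapes generic. The particles may be arbitrarily close to discs, but exactly round discs are not covered. The rate is not explicit and depends on $N$.

### 1.1. The main results

A *table* is a finite family of closed discs of a common radius $\rho$ in $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. Their lifts are the *scatterers*, and $\tau$ is the least distance between two of them. The table is *$\Lambda$-dilute* if:

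- **(T1)** $\tau\ge\Lambda\rho$;
- **(T2)** every segment of length $1/\Lambda$ meets the interior of a scatterer;
- **(T3)** no segment of length $1$ is tangent to three scatterers.

Such tables exist for every $\Lambda$. Start from a square lattice of small discs. Block its finitely many families of corridors by finitely many widely spaced parallel rows of extra discs, repeated with a large period. Then rescale and perturb.

A *particle of size $r$* is a convex body with analytic boundary and radii of curvature in $[r/2,2r]$, containing the disc of radius $r/2$ about $0$. Given particles $K_1,\dots,K_N$, let $b_i(n)\in\partial K_i$ be the point with outer unit normal $n$. Let $\mathbb F_0$ be the field generated by $\rho$ and the centres of the scatterers. The shapes are *generic* if:

- **(G)** for any $m$ distinct pairs $(i,n)$, the coordinates of the vectors $n$ and $b_i(n)$ have transcendence degree at least $2m$ over $\mathbb F_0$.

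Arbitrarily small random perturbations of given shapes are almost surely generic (Lemma 2.4).

The bodies $q_i+K_i$ have unit mass. They move freely without rotating, and collide elastically with each other and with the scatterers. Let $\Phi_t$ be the flow on the energy surface $\Omega=\{\sum|v_i|^2=1\}$, and let $\mu$ be the Liouville probability measure.

**Theorem 1.1 (Exponential mixing).** *For every $N\ge1$ there is $\Lambda$ with the following property. For every $\Lambda$-dilute table there is $r_0>0$ such that, for generic particles $K_1,\dots,K_N$ of size $r<r_0$ and every $\alpha\in(0,1]$, there are $C,\upsilon>0$ with*
$$\Big|\int f\cdot g\circ\Phi_t\,d\mu-\int f\,d\mu\int g\,d\mu\Big|\le Ce^{-\upsilon t}|f|_{C^\alpha}|g|_{C^\alpha}\qquad(f,g\in C^\alpha(\Omega),\ t\ge0).$$

**Corollary 1.2 (Diffusion).** *Let $q(t)\in\mathbb R^{2N}$ be the lifted position of the gas. Under $\mu$, the processes $T^{-1/2}(q(Tt)-q(0))$ converge in law, as $T\to\infty$, to a Brownian motion with positive definite covariance.*

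We do not prove a growth lemma. Instead we show that $\mu$ is the only measure whose entropy equals its volume growth rate, even among measures carried by singular trajectories. This is a form of strong positive recurrence, in the spirit of Buzzi, Crovisier and Sarig [BCS].

The paper is organised as follows. Section 2 collects geometric estimates, and Section 3 states the variational characterisation of $\mu$. Section 4 contains the main new step: generic shapes rule out singular measures of large entropy. It uses a predimension count, an idea from model theory [H, LG]; algebraic methods were introduced for hard balls in [SS]. Section 5 refines Ruelle's inequality, and Section 6 builds a Young tower. Section 7 proves ergodicity and exponential tails. Section 8 proves a Dolgopyat estimate [D] from the symplectic structure, a strategy going back to [L, Ts]. Section 9 completes the proofs.

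**Notation.** The constants $c_0,C_0,n_1$ depend only on $N$. The constants $c,C>0$ and $\theta\in(0,1)$ may depend on everything already fixed. A *body* is a particle or a scatterer. We put $d=2N-1$.

## 2. Preliminary lemmas

### 2.1. Walls, Jacobi fields and fronts

The gas is a billiard in $\mathbb R^{2N}/\mathbb Z^{2N}$. Its lifted *walls* are convex cylinders $\{\pi q\in\mathcal C\}$, where the *type* $\pi q$ is $q_i$ or $q_i-q_j$. The planar body $\mathcal C$ has radii of curvature comparable to $\sigma=\rho$ in the first case and to $\sigma=r$ in the second.

At a collision, $y=\pi q$ is the *contact position*, $n$ is the normal to $\mathcal C$, and $w=\pi v$ is the incoming relative velocity. We set
$$\iota=|w\cdot n|,\qquad \varkappa=|w|^2/(\sigma\iota),$$
and call $\varkappa$ the *strength*.

A trajectory is *regular* if it touches the walls only in transversal collisions, one at a time. Its *word* is its sequence of lifted walls, modulo $\mathbb Z^{2N}$. Its *itinerary* records only the ordered list of walls of each particle.

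At a collision a Jacobi field $(\delta q,\delta v)$ becomes $(R\delta q,R(\delta v+\mathcal K\delta q))$. Here $R$ is the reflection, and $\mathcal K\ge0$ has rank one, norm comparable to $\varkappa$, and kernel $\{\pi\delta q\parallel w\}$. Hence $Q=\delta q\cdot\delta v$ is nondecreasing and there are no conjugate points. A field with $\delta v\equiv0$ is *neutral*. A regular segment is *sufficient* if its only neutral fields are multiples of the flow direction. A trajectory is sufficient if it contains such a segment.

For a time interval $I$, let $J_I$ be the Jacobian of $\delta q(\text{start})\mapsto\delta q(\text{end})$ on fields starting with $\delta v=0$. Write $J_t=J_{[0,t]}$. The solution of the Riccati equation is monotone in its initial value and in the matrices $\mathcal K$. Therefore
$$J_I\ge\prod_lJ_{I_l}\ge1,\qquad J_I\ge1+c_0\varkappa s. \tag{2.1}$$
The $I_l$ are disjoint subintervals of $I$. The second bound holds if $I$ contains a collision of strength $\varkappa$ and the following time $s$.

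A *convex front* is a set $\{(q,\nabla U(q))\}$, with $U$ smooth and convex on a ball and $|\nabla U|=1$. The measure $\mu$ is an average of volumes on the flat fronts $\{v=\mathrm{const}\}$.

**Lemma 2.1.** *Almost every point of a convex front has a regular future. If $A$ is the set of points of the front with a given itinerary on $[0,t)$, then $\int_AJ_t\,dq\le C(1+t)^{2N}$.*

*Proof.* Regular images of the front project locally diffeomorphically to configuration space, with Jacobian at least $J_t$. By Sard's theorem, the trajectories tangent to a wall or meeting two walls at once form a null set.

Compare two trajectories with the same itinerary, and write $\Delta$ for differences. For corresponding flights of one particle, of durations $T,T'$,
$$\Delta v_i\cdot\Delta(Tv_i)-\tfrac12\Delta T\,\Delta|v_i|^2=\tfrac12(T+T')|\Delta v_i|^2 .$$
Sum over all flights. By conservation of energy, the increment of $\Delta q\cdot\Delta v$ over $[0,t]$ is the sum of these right-hand sides and of positive multiples of $\Delta(\iota n)\cdot\Delta y$. The latter terms are nonnegative by convexity.

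If $\Delta q(t)=0$, all terms vanish. The two trajectories then undergo the same reflections, so they coincide. Thus $q\mapsto q(t)$ is injective on $A$, with image in a ball of radius $C+t$. ∎

### 2.2. Counting collisions

Burago, Ferleger and Kononenko [BFK] proved the following. Suppose finitely many convex walls in Euclidean space intersect and satisfy $\operatorname{dist}(q,\bigcap W)\le C_0\max\operatorname{dist}(q,W)$. Then the number of collisions is bounded in terms of $C_0$ and the number of walls.

This applies to $N$ particles in the plane with at most one scatterer, uniformly in $r\le\rho$. To check the inequality, contract each connected group of particles towards one point, chosen in the scatterer if the group is attached to it. Let $n_0$ be the resulting bound, and put $n_1=Nn_0+1$.

**Lemma 2.2.** *Let $\Lambda$ be large and $r\le\rho$. On a regular trajectory:*

*(a) a time interval $I$ with $n_1$ collisions contains one with $|w|\ge c_0\tau/|I|$;*

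*(b) any $n_1$ consecutive collisions include one with a scatterer;*

*(c) if $[0,t]$ contains $pn_1$ collisions, then $J_t^2\ge(c_0\Lambda)^{p-1}c_0\tau/t$.*

*Proof.* Among $n_1$ consecutive collisions, some group of particles connected by collisions has more than $n_0$.

If (a) fails for small $c_0$, this group keeps diameter less than $\tau/4$, so it lifts to the plane. If it touches a scatterer, all its speeds are so small that it touches no other. This contradicts [BFK].

If (b) fails, each particle moves at most $(n_1+1)/\Lambda$, by (T2). The group again lifts to the plane, with the same contradiction.

For (c), split $[0,t]$ into intervals $I_1,\dots,I_p$ with at least $n_1$ collisions each. Since $\varkappa\ge|w|/\rho$, part (a) and (2.1) give $J_{I_l\cup I_{l+1}}\ge c_0\Lambda|I_{l+1}|/|I_l|$. Multiply over even $l$ and over odd $l$, and use $|I_p|\ge c_0\tau$. ∎

In particular, the number of collisions per unit time is bounded above. By (T2) it is also bounded below.

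**Lemma 2.3.** *Suppose two regular trajectories have the same word on a time interval of length at most $1$. Their final distance is at most $C\prod_e(1+\varkappa_e)$ times their initial distance, the product being over the collisions of the first one.*

*Proof.* Consider one collision. Let $D$ be the distance between the incoming affine functions of time, and use primes for the second trajectory. Then $y'-y=(t'-t)w+O(D)$.

If $t'<t$, the inequality $n\cdot(y'-y)\le0$ gives $|t'-t|\iota\le CD$. If $t'>t$, then $w\cdot n'\le CD$ and strict convexity give $|y'-y|^2\le Cn'\cdot(y'-y)\le CD$. Hence again $|t'-t|\iota\le C|y'-y|^2+CD\le CD$.

In both cases $|w||n'-n|\le C(1+\varkappa)D$. The reflection adds a multiple of $(s-t)\iota n$ to the position at time $s$, and the claim follows. ∎

**Lemma 2.4.** *Add to the support functions of $K_1,\dots,K_N$ small Fourier series with independent, absolutely continuous, exponentially decaying coefficients. Then (G) holds almost surely.*

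*Proof.* Fix $m$ and condition on the coefficients of order greater than $m$. Trigonometric polynomials of order $m$ interpolate $1$-jets at $m$ points. So the data in (G) are a submersive function of the $m$ normals and the remaining coefficients. The preimage of an $\mathbb F_0$-variety of dimension less than $2m$ has codimension greater than $m$, and projects to a null set of coefficients. There are countably many such varieties. ∎

## 3. Entropy and volume growth

A *history* is a limit of regular bi-infinite trajectories, uniformly on compact time intervals. We retain both the curve $q(\cdot)$ and the ordered list of collision times and walls, called *marks*. By Lemma 2.2(a), histories form a compact metrisable space on which $\Phi_t$ acts continuously.

At each mark the velocity is reflected in the wall. The mark is *effective* if $\iota>0$. We put $\varkappa=0$ if $w=0$, and $\varkappa=\infty$ if $\iota=0\ne w$. We extend $J_t$ by taking its lower semicontinuous envelope.

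Let $\nu$ be an invariant probability on histories. Choose a unit cube as fundamental domain, with $\nu$-null boundary, and lift $q(0)$ to it. Let $\xi_t$ be the finite partition according to the itinerary on $[0,t)$ and the cube containing $q(t)$. Set
$$h(\nu)=\lim\frac1tH_\nu(\xi_t),\qquad\chi(\nu)=\lim\frac1t\int\log J_t\,d\nu .$$
The limits exist by sub- and superadditivity. The number $h(\nu)$ is finite and at most the Kolmogorov–Sinai entropy.

Both quantities are integrals over the ergodic components. For $h$, this holds because $\xi_n$ is coarser than the join of $n$ translates of $\xi_1$, whose mutual information with the component is $o(n)$.

**Theorem 3.1.** *Under the hypotheses of Theorem 1.1, $h(\nu)\le\chi(\nu)$, with equality if and only if $\nu=\mu$.*

We prove Theorems 1.1 and 3.1 together, by induction on $N$. The constants $\Lambda$ and $r_0$ are chosen to work for every subset of the particles. A subsystem with positive energy is brought to unit speed by a time change, which multiplies $h$ and $\chi$ by the same factor.

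The next lemma converts Theorem 3.1 into large deviation estimates.

**Lemma 3.2.** *Let $m_0$ be $\mu$ or the volume on a convex front. Let $m_t\le e^{o(t)}m_0$ be probability measures, with $t\to\infty$ along a sequence, whose averages $\frac1t\int_0^t\Phi_{s*}m_t\,ds$ converge to $\nu$. Then*
$$\chi(\nu)t-o(t)\le\int\log J_t\,dm_t\le H_{m_t}(\xi_t)+o(t)\le h(\nu)t+o(t).$$

*Proof.* For a front, extend the trajectories to the past arbitrarily. By Lemma 2.1, $\int_AJ_t\,dm_t\le e^{o(t)}$ for every $A\in\xi_t$. Jensen's inequality on each $A$ gives the middle bound.

For the outer bounds, cut $[0,t]$ into blocks of length $L$ and average over the offset. On the left, use (2.1) and lower semicontinuity. On the right, use subadditivity and concavity of entropy, as in Misiurewicz's proof of the variational principle. The atoms of $\xi_L$ have $\nu$-null boundaries, since $\nu$ is flow invariant. Finally let $L\to\infty$. ∎

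## 4. The structure of histories for generic shapes

**Proposition 4.1.** *Let $\nu$ be ergodic with $\chi(\nu)<\infty$. The particles split into clusters $A_1,\dots,A_p$ and a remainder $Z$, and different parts almost surely never touch. Each marginal $\nu_{A_l}$ is carried by regular sufficient trajectories. If $Z\ne\emptyset$, either $Z$ is at rest and $h(\nu_Z)=0$, or $h(\nu_Z)<\chi(\nu_Z)$. Moreover,*
$$h(\nu)\le\sum h(\nu_{A_l})+h(\nu_Z),\qquad\chi(\nu)\ge\sum\chi(\nu_{A_l})+\chi(\nu_Z). \tag{4.1}$$

### 4.1. Fresh collisions

Fix a history, and consider positive times. Its *events* are of two kinds:

- the effective collisions, in their order;
- the *idle* events, at which a wall is touched with nonzero incoming relative velocity but without effective collision on it.

Idle events are listed after the collisions occurring at the same time. An event *uses* one boundary point $b_i(n)$ of each particle taking part. Between events the positions are affine functions of time, which we call *lines*.

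Consider the field generated over $\mathbb F_0$ by the initial state and the data $(n,b_i(n))$ of the points used so far. The current lines are algebraic over it. Let $\mathfrak d$ be its transcendence degree minus twice the number of points used. By (G), $\mathfrak d\ge0$. An event acts on $\mathfrak d$ as follows.

- If it uses only old points, nothing changes.
- If it uses one old and one new point, its normal is known and its time determines the new data. So $\mathfrak d$ drops.
- If it uses only new points, its data are determined by its time, its normal and, for a pair, one of the two points. So $\mathfrak d$ does not increase. It drops if the event is idle, since then $n\perp w$ or the time is that of a collision.

Hence $\mathfrak d$ is constant after a finite *early period*. Let $\mathbb F$ be the algebraic closure of the field obtained at its end. From now on we consider only later events.

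Each later event either uses only old points, or is a *fresh* collision $p$. The latter is an effective collision at new points, whose time $t_p$ and normal $n_p$ are algebraically independent over all earlier data. For a pair, the two coordinates of $b_i(n_p)$ are further independent parameters.

A point introduced by $p$ can be reused only by the same particles, in an event of the same type. Indeed, distinct fresh normals are independent. Also, a point introduced in a pair collision cannot touch a scatterer, because no line depends on $b_i(n_p)$. The contact position at a reuse is $y_p$ plus a constant in $\mathbb F^2$, where $y_p$ is the relative position at time $t_p$.

Thus all lines and contact positions are polynomials over $\mathbb F$ in the independent variables $(t_p,n_p)$. **Every algebraic relation that they satisfy is therefore an identity.** We may also use as variables the *mirrors* $(n_p,\,n_p\cdot y_p)$. Each collision is then an affine reflection determined by its mirror, and velocities depend only on the normals.

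The *instant* of $p$ is the set of events at time $t_p$; it begins with $p$. An event of this instant that does not use the points of $p$ has a contact position independent of $t_p$. Its two bodies therefore had equal velocities before the instant. We say that they were *comoving*.

We call $p$ *clean* if its instant contains no other effective collision. The instant acts on velocities by an orthogonal matrix $I(n_p)$. This matrix fixes the incoming velocity when the variable $n_p$ is orthogonal to $w_p$. We call such a value *null*.

For $t$ outside instants, let $\mathbb F_t$ be the algebraic closure of the field generated by $\mathbb F$ and the normals of the collisions after $t$. Let $V_t\subset\mathbb C^{2N}$ be the smallest variety defined over $\mathbb F_t$ that contains $v(t)$. It is irreducible.

For $t'>t$, the variety $V_{t'}$ contains the image of $V_t$ under the intervening reflections. So $\dim V_t$ is nondecreasing, and constant after some time $t_0$. After $t_0$, the variety $V_t$ is simply transported by the reflections.

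### 4.2. Free particles

A particle is *free* from some time on if each of its later events uses a point introduced in the same instant.

**Lemma 4.2 (No return).** *Let $g$ be a clean collision of particle $j$. Assume that $g$ is with a scatterer, or that just before $g$ we have $v_j\neq0$ and $V$ is invariant under rotations of $v_j$. If $r/\rho$ is small, then $j$ is free from $g$ on, and is never again comoving with another body.*

*Proof.* Let $s$ be a time just after $g$ in the first case, and just before $g$ in the second. Let $e$ be the first event of $j$ after $s$ that violates freeness, with $e=\infty$ if there is none.

*Step 1.* For $t$ between $s$ and $e$, outside instants, we claim:

$(*)$ Any relation between $v(t)$ and the mirrors of the collisions between $t$ and $e$ remains true on a family of velocity vectors in which $v_j$ runs over a circle and the other components are constant.

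At $t=s$, vary $n_g$ in the first case, and rotate $v_j$ in the second. Offsets of mirrors may appear in the relation, since velocities do not depend on them.

The claim passes through collisions not involving $j$. While it holds, $j$ is comoving with no body. So $j$ takes part in an instant only through the fresh points of that instant. These are not used again before $e$, and the claim passes through the instant by taking its normal null.

It remains to exclude $e\neq\infty$. Let $p$ be the last fresh collision of $j$ before $e$. Then $t_e>t_p$, since $j$ is not comoving. Let $l$ be the partner of $j$ in $e$.

*Step 2.* Vary $n_p$, keeping $t_p$ and all later mirrors fixed. The positions at time $t_p$ of all subsequent lines do not change. Nor does the contact position of $e$. Since $t_e\ne t_p$, the direction of $w_e$ is independent of $n_p$.

If $p$ is with a scatterer, $w_e$ runs over a circle, which is a contradiction. So $p$ is a collision with a particle $k$.

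Let $u\in\mathbb R^{2N}$ have $n_p$ in slot $j$ and zeros elsewhere. The instant changes $v$ by $(w_p\cdot n_p)(Iu-u)$. Hence
$$w_e=w^0+(w_p\cdot n_p)\,G,$$
where $w^0$ is the value for null $n_p$, and $G$ depends only on normals. Constancy of the direction gives $G\wedge w^0=0$. By $(*)$ we may let $w^0$ run over a circle, so $G=0$.

Slot $j$ of $Iu$ equals $(1-\varphi)n_p$. All impulses on $j$ have the same direction and the masses are equal. So $\varphi\ge1$, with equality only if $j$ collides just once in the instant. The other slots have total squared norm $1-(1-\varphi)^2$, which later reflections preserve.

Now $G=0$ says that $l$ is a particle whose slot equals $-\varphi n_p$ when $e$ occurs. This forces $\varphi=1$, and all other slots vanish. Thus $j$ gives the velocity $x=(w_p\cdot n_p)n_p$ to $k$, in a single collision. The product $O$ of the subsequent reflections before $e$ satisfies
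$$O(x\text{ in slot }k)=-x\text{ in slot }l \tag{4.2}$$
for all $x\in\mathbb R^2$ and all values of the later normals.

*Step 3.* By (4.2), the line of $l$ at $e$ is minus the line of $k$ just after $p$, plus a constant vector depending only on mirrors. The derivative of this vector with respect to a mirror introduced after $p$ must be parallel to $w_e=w^0$. By $(*)$ it vanishes. So the line of $l$ at $e$ does not depend on those mirrors.

Let $X$ be the variation of the lines of the particles other than $j$ produced by varying $n_p$ as in Step 2. It satisfies $\delta q=(t-t_p)\delta v$, and at $e$ it is supported on $l$. For a fresh collision $p'$ after $p$, the variation $X$ slides the contact position along the mirror by an amount $\delta y_{p'}$. This amount is the same at all uses of that mirror.

Let $Y$ be the variation produced by rotating the mirror $p'$ about $y_{p'}$. At $e$ it vanishes on $l$, so the symplectic product of $X$ and $Y$ is zero. This product is preserved by free flight and by fixed mirrors. Each effective use of $p'$ changes it by the same nonzero constant times $\iota\,\delta y_{p'}$. All these $\iota$ are positive, so $\delta y_{p'}=0$.

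Thus $X$ moves no contact position before $e$. Suppose $l$ has an effective collision between $t_p$ and $e$, strictly after $t_p$, and take the last one. Its outgoing relative velocity is, up to sign, a constant minus $x$. Since its contact position does not move, this velocity is parallel to $dx/dn_p$, identically in $n_p$. This is impossible, because $x$ runs over a circle.

*Step 4.* Therefore (4.2) already holds at the end of the instant of $p$. Total momentum changes only at collisions with a scatterer. The instant contains fewer than $n_1$ of them, and their normals lie within $C_0r/\rho$ of one direction. For $x$ orthogonal to that direction, the total momentum changes by at most $C_0(r/\rho)|x|$. This contradicts (4.2). ∎

**Lemma 4.3.** *Let $p$ be a fresh collision, after $t_0$, of a particle $j$ made free by Lemma 4.2. Then $p$ is clean and leaves $V$ unchanged, and $V$ is invariant under all reflections of the type of $p$.*

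*Proof.* Let $V^\mp$ be the varieties before and after the instant. The normal $n_p$ is independent of the incoming velocity and of the other normals, and it is not used again. So $V^\mp$ are defined over a field over which $n_p$ is transcendental. The equality $I(n_p)V^-=V^+$ therefore holds for all $n_p$.

A null value shows that $V^+$ contains the incoming velocity. Hence $V^+\supset V^-$, and the two are equal. In particular, bodies comoving before the instant are comoving after it.

Suppose $p$ is not clean. The other effective collisions form a connected graph on comoving bodies, which contains the partner of $j$ but not $j$. All its particles undergo the same change of velocity. This change is zero if the graph contains a scatterer, and parallel to $n_p$ otherwise.

Let $\mathbf e\perp n_p$. At each particle, the $\mathbf e$-components of the impulses along the edges sum to zero. None of these components vanishes, since older normals differ from $\pm n_p$.

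Orient each edge from the body that pushes in direction $\mathbf e$ to the one that is pushed. Planar convex bodies with disjoint interiors can be translated to infinity in a given direction, one at a time, without obstruction [GY]. So the oriented graph is acyclic. It has a source and a sink, and one of them is a particle. There the impulses cannot balance.

Hence $p$ is clean, and $I(n_p)$ is the reflection with normal $n_p$. ∎

Let $\mathsf A$ be the smallest set of particles with these two properties:

- it contains every particle that has infinitely many clean collisions with scatterers;
- it contains every particle that collides infinitely often with one of its members.

Its *clusters* are the connected components of the graph of pairs that collide infinitely often.

**Lemma 4.4.** *After some time, every touch involving $\mathsf A$ is a clean collision with a scatterer or with a particle of the same cluster. Each cluster then moves on a regular sufficient trajectory.*

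*Proof.* A particle $j$ with infinitely many clean scatterer collisions is free, by Lemma 4.2. By Lemma 4.3, $V$ is eventually invariant under rotations of $v_j$, and this invariance persists.

If $j$ later collides with $k$, that collision is clean, and $V$ is invariant under reflections of this type. Two of them, with orthogonal normals, exchange $v_j$ and $v_k$. So $V$ is invariant under rotations of $v_k$, and $v_k\ne0$. Lemma 4.2 makes $k$ free.

Thus all of $\mathsf A$ is eventually free. A free particle is never comoving and has no idle event. Distinct fresh collisions have distinct times. This proves the first assertion and regularity.

The neutral fields of a cluster on $[t_1,t]$, with $t_1$ large, form a decreasing family of spaces. Take $t$ at which it has stabilised. It has a basis defined over the data up to time $t$. For a basis vector $\delta q$, neutrality at each later collision is an identity in the later normals.

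Take these normals null; they then fix both $v$ and $\delta q$. We obtain $\pi\delta q=\alpha_\pi\,\pi v$ at time $t$, for every recurring type $\pi$.

Now let one normal $n$ of type $\pi$ vary, and let $\pi'\neq\pi$ be a recurring type sharing a particle with $\pi$. The fixed vector $\pi'(\delta q-\alpha_\pi v)$ is parallel to $\pi'R(n)v$, which runs over a circle. So it vanishes, and $\alpha_{\pi'}=\alpha_\pi$.

By connectedness, all $\alpha_\pi$ equal some $\alpha$. Since a scatterer type recurs, $\delta q=\alpha v$. ∎

### 4.3. The remaining particles have small entropy

**Lemma 4.5.** *If $\nu$ is ergodic, $\chi=\chi(\nu)<\infty$, and $\mathsf A=\emptyset$ almost surely, then $\chi>0$ and $h(\nu)\le\chi/2$.*

*Proof.* In this proof $C$ does not depend on $r$. Let $f$ be the frequency of marks. By (T2) and Lemma 2.2(c),
$$f\ge1,\qquad\chi\ge\frac{f\log(c_0\Lambda)}{2n_1}.$$
Call a mark *strong* if $\varkappa\ge r^{-1/4}$. By (2.1), strong marks have frequency at most $C\chi/\log(1/r)$.

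A *leg* is the path of a particle between two consecutive scatterer marks, ends included. It is *straight* if it has no strong mark and its speed reaches $r^{1/8}$.

On a straight leg, pair collisions have $|w|\le r^{3/4}$. By (T2), the leg lasts at most $Cr^{-1/8}$ and stays within $Cr^{1/2}$ of its final line. Its final mark has $\iota\ge r^{1/2}/2$. If that mark is fresh and not clean, the next collision in its instant has $|w|=2\iota$, and is strong.

Call a leg *bad* if it joins different scatterers and either is not straight or ends in a fresh collision. There are only finitely many clean scatterer collisions. A leg between different scatterers with speed below $r^{1/8}$ lasts at least $\tau r^{-1/8}/2$. So bad legs have frequency at most
$$\eta=C\big(\chi/\log(1/r)+r^{1/8}\big).$$

We now encode the itinerary. The walls of the early period, its pattern of repeated points, and the ideal of relations among its data take countably many values. Discarding a set of arbitrarily small measure, we may assume that they take finitely many. After the early period we record:

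- the positions to within $1/100$, at times that are multiples of $1/100$, and the number of marks between these times;
- for each mark, its type and whether it is effective or fresh;
- for each leg, whether it is bad and whether it returns to the same scatterer;
- for each bad leg, its final scatterer, at a cost of $C$ bits.

We show by induction that $C_0$ further bits per mark determine the walls and the points used. This information determines the current lines as polynomials. It therefore tells us which old contact positions lie on a given relative line.

The wall of a pair mark is known from the positions. Consider a leg between different scatterers that is not bad. It ends on a scatterer which carries an old contact position on the current line. Any other such scatterer between its two ends is nearly tangent to the leg. By (T3) and compactness, there are at most two of these when $r$ is small. So the final scatterer is among the first three candidates in one of the two directions. Given the wall, the line contains at most two contact positions.

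Hence $h(\nu)\le C_0f+C\eta$. Choose first $\Lambda$ large and then $r$ small. ∎

*Proof of Proposition 4.1.* The set $\mathsf A$ and its clusters do not depend on the origin of time, so they are almost surely constant. By stationarity, the conclusions of Lemma 4.4 hold at all times.

Let $Z$ be the complement of $\mathsf A$. If $Z$ is at rest, it has fewer than $n_1$ marks, by Lemma 2.2(a). Otherwise Lemma 4.5 applies to it.

An itinerary is the collection of the itineraries of the parts. For nearby regular trajectories, $J_t$ is the product of their Jacobians. This gives (4.1). ∎

## 5. A covering estimate near the singularities

In Sections 5 and 6, $\nu$ is ergodic and carried by regular sufficient trajectories, with $\chi=\chi(\nu)<\infty$.

By (2.1) and Lemma 2.3, the derivative of the flow is log-integrable. By Wojtkowski's theorem [W], there are $d$ positive and $d$ negative Lyapunov exponents. The Riccati solutions defining $J_t$, started further and further in the past, increase to the unstable one. So $\chi$ is the sum of the positive exponents.

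Consider the flight from collision $j$, at time $t_j$, to collision $j+1$. Its *regularity* $\zeta_j$ is the minimum of $1$, $\iota_j$, $\iota_{j+1}$, its length, and its distance from the other walls.

This is a positive subanalytic function on the $2d$-dimensional set of regular flights. By the Łojasiewicz inequality, $\{\zeta\le e^{-s}\}$ lies within $Ce^{-as}$ of a bounded subanalytic set of dimension at most $2d-1$, for some $a>0$. In particular, its Liouville measure is exponentially small in $s$.

Let $D_{R,t}$ be the largest total length of disjoint intervals $[t_j-s,t_j+s]\subset[0,t]$ with integer $s\ge R$ and $\zeta_j\le e^{-s}$.

**Proposition 5.1.** *There is $\gamma>0$ with the following property. Let $m_t$ be probabilities on regular trajectories whose time averages converge to $\nu$, with $\int\log J_t\,dm_t\le\chi t+o(t)$. Then*
$$\limsup_{R\to\infty}\limsup_{t\to\infty}\frac1t\Big(H_{m_t}(\xi_t)+\gamma\int D_{R,t}\,dm_t\Big)\le\chi .$$
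*In particular, $h(\nu)\le\chi$.*

*Proof.* We first show that
$$\lim_{A\to\infty}\limsup_t\frac1t\int\sum_{t_e\le t-1,\ \varkappa_e>A}\log\varkappa_e\,dm_t=0. \tag{5.1}$$
Choose $L$ with $\int\log J_L\,d\nu>(\chi-\varepsilon)L$. For large $A$, this remains true after discarding histories with a collision of strength at least $A$ in $[-1,L+1]$.

The retained blocks of length $L$ are disjoint from the unit intervals following such collisions. By (2.1), $\log J_t$ is at least the sum over the retained blocks plus $c\sum\log\varkappa_e$. Average over the offset of the blocks to obtain (5.1).

Fix $\lambda>0$ smaller than $a$ and than a third of the least positive exponent. Given $\varepsilon>0$, choose $A$ by (5.1), and then $\varepsilon'$ with $\varepsilon'\log A<\varepsilon$. For large $L$, Oseledets' theorem gives an open set $G$ with $\nu(G)>1-\varepsilon'$ and the following properties for $x\in G$:

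- the flights in $[-L-2,L+2]$ have regularity bounded below;
- at $\Phi_ux$, for $0\le u\le1$, the derivatives $D\Phi_{\pm L}$ have exactly $d$ singular values above $e^{\lambda L}$, and the product of those above $1$ is at most $e^{(\chi+\varepsilon)L}$.

Fix a small $\delta>0$. We encode the word of a trajectory by following it, forwards or backwards, through a sequence of balls of radius at most $\delta$.

If the trajectory was in $G$ during the last unit of time, we take a *good step* of length $L$. Given the current ball, there are boundedly many words for this step, and each is a smooth branch. Specifying the word and a next ball of the same radius costs at most $(\chi+2\varepsilon)L$. If the radius is multiplied by $e^{\lambda L}$, the cost is at most $(\chi+2\varepsilon-d\lambda)L$.

Otherwise we take a *bad step* of length $1$ and keep the radius. By Lemma 2.3, its cost is at most $C(1+\sum\log(1+\varkappa_e))$. The expected number of bad steps is at most $C\varepsilon't$. By (5.1), their expected total cost is at most $C\varepsilon t$.

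Take a family of intervals realising $D_{R,t}$. In the gaps between them, we start from a ball of radius $\delta$ and keep the radius constant.

In an interval $[t_j-s,t_j+s]$, we start at $t_j$ from a ball of radius $\delta e^{-\lambda s}$. Since $\zeta_j\le e^{-s}$, choosing this ball costs only $(2d-1)\lambda s+C_\delta$. We then proceed outwards in both directions, enlarging the radius at each good step. Apart from terms charged to bad steps, the cost of the interval is at most
$$(2d-1)\lambda s+2s(\chi+2\varepsilon-d\lambda)+C_{\delta,L}=2s(\chi+2\varepsilon)-\lambda s+C_{\delta,L}.$$

For large $R$, half of the gain $\lambda s$ absorbs the constant $C_{\delta,L}$, the cost of restarting, and the cost of recording $s$. We obtain a prefix code for $\xi_t$ of expected length at most
$$(\chi+C\varepsilon)t-\frac\lambda4\int D_{R,t}\,dm_t+o(t).$$
Entropy is at most the expected length. The last assertion follows by taking $m_t=\nu$. ∎

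## 6. Construction of a Young tower

In this section we assume in addition that $h(\nu)=\chi$. Trajectories are indexed by their collisions.

### 6.1. Comparing polygons

Let $x$ be regular, with collision points $p_j\in\mathbb R^{2N}$, unit normals $\mathbf n_j$, outgoing velocities $v_j$ and flight lengths $\ell_j$. A *competitor* is a sequence $(p'_j,v'_j)$ such that:

- $p'_j$ lies in the $j$-th wall, and $|v'_j|\le1$;
- $p'_{j+1}-p'_j=\ell'_jv'_j$, where $\ell'_j=|p'_{j+1}-p'_j|$;
- $v'_j-v'_{j-1}$ lies in the outer normal cone of the wall at $p'_j$.

Regular trajectories with the same word are competitors. So is a shortest polygon with given endpoints and with vertices in the walls.

Put $Q_j=\Delta p_j\cdot\Delta v_j$ and $E_j=Q_{j+1}-Q_j$, where $\Delta p=p-p'$ and $\Delta v=v-v'$. Convexity gives
$$E_j\ge\tfrac12(\ell_j+\ell'_j)|\Delta v_j|^2+c\,\iota_{j+1}\,\mathbf n_{j+1}\cdot\Delta p_{j+1},\qquad\mathbf n_j\cdot\Delta p_j\ge c|\pi\Delta p_j|^2. \tag{6.1}$$

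Fix a compact set of regular sufficient segments with a common word, whose interior $\nu$ visits with positive frequency. We refer to occurrences of such segments as *visits*.

**Lemma 6.1.** *Consider a competitor on $[a,b]$. Let a subinterval of length $s$ contain $j$, $j+1$ and a visit of $x$, and let $\zeta$ be the least regularity in it. Suppose $x$ has $n_-$ disjoint visits to its left and $n_+$ to its right. Then*
$$|\Delta p_j|+|\Delta p_{j+1}|+|\Delta v_j|\le Cs\zeta^{-2}\big(\theta^{n_-}|Q_a|+\theta^{n_+}|Q_b|\big)^{1/2},$$
*provided the right side is at most $1$.*

*Proof.* Let $\mathsf d$ be the sum of $|\Delta p_i|+|\Delta v_i|$ over a visit. We claim that $\sum E_i\ge c\min(\mathsf d,\mathsf d^2)$ there.

Otherwise, divide by $\mathsf d$ and pass to a limit. Using (6.1) and $\ell'_i\le C(1+\mathsf d)$, we obtain $\delta p\ne0$ with $\pi\delta p_i=0$ and $\delta p_{i+1}-\delta p_i\parallel v_i$. This defines a neutral field that is not a multiple of the flow direction, which is a contradiction.

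Since $|Q_i|\le2\min(\mathsf d,\mathsf d^2)$, each visit multiplies a positive $Q$ by at least $1+c$. The same holds backwards for a negative $Q$. So the sum $E$ of the $E_i$ over the subinterval is at most $C(\theta^{n_-}|Q_a|+\theta^{n_+}|Q_b|)$. At the visit inside it, $\mathsf d\le C\sqrt E$.

Let $u_i$ be the norm of the component of $\Delta p_i$ orthogonal to $v_i$. The reflection at $p_{i+1}$ moves $\Delta p_{i+1}$ by $2\mathbf n_{i+1}\cdot\Delta p_{i+1}$. So (6.1) gives
$$|u_{i+1}-u_i|\le(2\ell'_iE_i)^{1/2}+CE_i/\zeta,\qquad|\Delta p_i|\le C\zeta^{-1}(u_i+E/\zeta).$$
Sum from the visit to $j$, using $\ell'_i\le C+|\Delta p_i|+|\Delta p_{i+1}|$. Finally, $|\Delta v_j|^2\le2E/\zeta$. ∎

For two regular trajectories, $|Q_a|$ grows at most linearly in $|a|$. So the cylinders around a typical point shrink to that point. Hence there is a *magic word* of positive frequency whose occurrence always forces a visit.

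### 6.2. The base of the tower

Let $\beta>0$ be less than a quarter of the frequency, per collision, of disjoint magic words. Choose $\varepsilon\ll\beta\log(1/\theta)$, then $\varepsilon'\ll\varepsilon$, and then a large integer $m$.

Let $s(x,j)$ be the least $s\ge m$ such that:

- each of $[j-s,j]$ and $[j,j+s]$ contains at least $\beta s$ disjoint magic words;
- every regular trajectory with the same word as $x$ on $[j-s,j+s]$ has $\zeta_j\ge e^{-\varepsilon s}$.

The inequality $s(x,j)\le s$ depends only on the word of $x$ on $[j-s,j+s]$. Put
$$\mathcal R_0=\{x:\ s(x,j)\le m+|j|/2\ \text{ for all }j\in\mathbb Z\}.$$

Say that $x$ *fails at $(j,s)$* if the first condition above is violated, or if $\zeta_i<e^{-\varepsilon's}$ for some $|i-j|\le s$. By Lemma 6.1, if $s\ge m$ and $x$ does not fail at $(j,s)$, then $s(x,j)\le s$.

**Lemma 6.2.** *The frequency of collisions from which one sees a failure at some $(j,s)$, with $s\ge M$ and $|j|\le2s$, tends to $0$ as $M\to\infty$.*

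*The same holds for measures $m_t$ as in Proposition 5.1 with $H_{m_t}(\xi_t)\ge\chi t-o(t)$, counting only failures whose windows lie in $[0,t]$.*

*Proof.* By Vitali's covering lemma, the number of collisions that see a failure of regularity is at most $C_{\varepsilon'}D_{\varepsilon'M/2,t}$. Apply Proposition 5.1.

For large $M_0$, blocks of $M_0$ collisions with fewer than $3\beta M_0$ disjoint magic words have arbitrarily small frequency. A failure of the other kind, with $s\gg M_0$, means that such blocks start at half of the indices of a nearby interval of length $s$. Apply the Hardy–Littlewood maximal inequality.

For $\nu$ itself, take $m_t=\nu$, first bound $s$ from above, and then remove the bound by monotone convergence. ∎

Thus $\mathcal R_0$ has positive measure for large $m$. Fix a typical point $x_*\in\mathcal R_0$. It is not periodic, since $h(\nu)>0$. Let $\mathcal R$ be the intersection of $\mathcal R_0$ with the cylinder of $x_*$ on $[-m',m']$, where $m'\gg m$. As $m'\to\infty$, its diameter tends to $0$ and its least return time tends to infinity.

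Let $\mathcal G$ be the countable set of first return words to $\mathcal R$. Suppose $x\in\mathcal R$ returns after $n$ collisions. Then, for $0\le j\le n$,
$$s(x,j)\le m+d_j/2,\qquad d_j=\min(j,n-j). \tag{6.2}$$
The corresponding windows lie in $[-m,n+m]$, where the word is determined by the return word.

Consequently, a regular trajectory whose word is a concatenation of elements of $\mathcal G$ lies in $\mathcal R$ at every junction. It does not lie in $\mathcal R$ in between. Indeed, such a visit would also occur for any $x\in\mathcal R$ with that first return word.

Let $B$ be a small $d$-dimensional ball, centred at the midpoint of flight $0$ of $x_*$ and orthogonal to it. States crossing $B$ have canonical coordinates $(a,\xi)$, in which the Liouville measure is $da\,d\xi$. For $g\in\mathcal G$, let $S_g(a,b)$ be the least length of a polygon with word $g$ from $a\in B$ to the point $b$ of the appropriate translate of $B$. This function is convex.

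**Lemma 6.3.** *The radius of $B$ and the constants below can be chosen independently of $g$ and of large $m'$.*

*(a) The minimising polygon is a regular trajectory. Its $j$-th vertex is $Ce^{-cd_j}$-Lipschitz in $(a,b)$.*

*(b) $D^2S_g$ is bounded and $C$-Lipschitz, and $\partial_a^2S_g,\ \partial_b^2S_g\ge c$.*

*(c) $M_g=\partial_a\partial_bS_g$ is invertible, $\|M_g\|\le C\theta^{|g|}$, and $\log|\det M_g|$ is $C$-Lipschitz.*

*Proof.* Compare the minimiser with a trajectory $x\in\mathcal R$ with return word $g$. By (6.1), the values of $|Q|$ at the two ends are at most $C(|\Delta a|+|\Delta b|)^2$.

Use the windows (6.2) successively, starting from either end. They show that there are at least $\beta(d_j/2-m)$ disjoint magic words between $j$ and each end. They also give a subinterval of length at most $m+d_j/2$ that contains $j$ and a magic word. On it, $\zeta\ge e^{-\varepsilon(2m+d_j)}$.

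By Lemma 6.1, the two polygons differ at $j$ by at most $Ce^{-cd_j}(|\Delta a|+|\Delta b|)$, with $c\gg\varepsilon$. For small $B$, this is much less than $\zeta_j$. So the minimiser is a regular trajectory of comparable regularity. Comparing two minimisers in the same way gives (a).

Varying only one endpoint, the same estimates give the bound on $\|M_g\|$ and the lower bounds in (b).

The second variation of length, for displacements $\delta p_j$ tangent to the walls, is
$$\mathcal H(\delta p)=\sum_j\ell_j^{-1}|P_j(\delta p_{j+1}-\delta p_j)|^2+\sum_j|v_j-v_{j-1}|\,\mathrm{II}_j(\delta p_j).$$
Here $P_j$ projects onto $v_j^\perp$, and $\mathrm{II}_j$ is the second fundamental form. The linear version of the recursion in Lemma 6.1 gives $|\delta p_j|^2\le Ce^{C\varepsilon d_j}\mathcal H(\delta p)$.

By (a), the derivative in $(a,b)$ of the $j$-th term of $\mathcal H$ has bounded rank. Its norm relative to $\mathcal H$ is at most $Ce^{(C\varepsilon-c)d_j}$, which is summable.

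It follows that the minimum of $\mathcal H$ over interior displacements, which is $D^2S_g$, is Lipschitz. So is $\log\det\mathcal H_{\rm int}$, where $\mathcal H_{\rm int}$ is the restriction to interior displacements. Finally, elimination of the interior variables gives
$$|\det M_g|=\frac{\prod_j(v_j\cdot\mathbf n_j)(v_j\cdot\mathbf n_{j+1})^*\,\ell_j^{-d}}{\det\mathcal H_{\rm int}},$$
where $^*$ denotes absolute value, and the normal to $B$ is used at the two ends. The logarithm of the numerator is Lipschitz by (a). ∎

For a sequence $(g_i)\in\mathcal G^{\mathbb Z}$, consider the equations
$$\partial_bS_{g_{i-1}}(a_{i-1},a_i)+\partial_aS_{g_i}(a_i,a_{i+1})=0.$$
As $m'\to\infty$, the coupling $M_g$ and the error at $a_i\equiv0$ tend to zero uniformly. For large $m'$, the contraction principle therefore gives a unique solution, and it lies in $B/10$.

Thus the return map $F$ of $\mathcal R$ is the full shift on $\mathcal G^{\mathbb Z}$. We write its points as $(\omega^-,\omega^+)$, the past and the future.

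Solve the same equations for $i\ge1$, with $a_0=a$ prescribed. This gives the stable leaf $\xi=-\nabla U_{\omega^+}(a)$, where
$$\nabla U_{\omega^+}(a)=\partial_aS_{g_0}(a,a_1),\qquad U_{\omega^+}(0)=0.$$
Similarly we get unstable leaves $\xi=\nabla V_{\omega^-}(a)$. The functions $U$ and $V$ are uniformly convex and uniformly $C^{2,1}$. In the $C^2$ norm they depend in a Hölder way on the sequences. The point $(\omega^-,\omega^+)$ minimises $U_{\omega^+}+V_{\omega^-}$.

Let $\psi$ be the logarithm of the Jacobian of $a_0\mapsto a_1$ along the stable leaf:
$$\psi=\log|\det M_{g_0}|-\log\det\big(\partial_b^2S_{g_0}+D^2U_{\sigma\omega^+}\big).$$
Here $\sigma$ denotes the shift. This function is Hölder.

For a finite sequence $u$ of letters, let $S_u$ be the composite length function, and let $e^{\psi(u)}$ be the exponential of the Birkhoff sum at any point of the cylinder $[u]$. Eliminating the intermediate points gives
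$$|\det\partial_a\partial_bS_u|\asymp e^{\psi(u)}. \tag{6.3}$$
So the set of states that follow $u$ from $B$ to $B$ has volume comparable to $e^{\psi(u)}$. These sets are disjoint for different $u$ with the same number $|u|$ of collisions.

**Proposition 6.4.** *The induced measure $\nu_{\mathcal R}$ is the Gibbs measure of $\psi$, which has zero pressure. For each $a\in B$, the laws of $\nabla U_{\omega^+}(a)$ and $\nabla V_{\omega^-}(a)$ have uniformly bounded densities. Moreover, $\nu\ll\mu$, and the Kolmogorov–Sinai entropy of $\nu$ is $\chi$.*

*Proof.* Disjointness gives $\sum_{|u|=n}e^{\psi(u)}\le C$. So $\psi$ has nonpositive pressure on every finite subalphabet, and hence on $\mathcal G$.

If $T$ is the return time, then $-\int\psi\,d\nu_{\mathcal R}=\chi\int T\,d\nu_{\mathcal R}$. By Abramov's formula and $h(\nu)=\chi$, the entropy of $\nu_{\mathcal R}$ is at least this number. So $\nu_{\mathcal R}$ is an equilibrium state of zero pressure. It is therefore the Gibbs measure [MU], and the entropy statement follows.

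Let $E\subset\mathbb R^d$ be compact. For $|u|=n$, the sets $\partial_aS_u(a,B)$ are disjoint. Their diameters tend to $0$ as $n\to\infty$, and by (6.3) their volumes are comparable to $\nu_{\mathcal R}[u]$. Hence
$$\nu_{\mathcal R}\{\nabla U_{\omega^+}(a)\in E,\ \text{collision }n\text{ is a return}\}\le C\operatorname{vol}(E)+o(1).$$
Average over $n$ and use the ergodic theorem. This gives the density bound.

The same argument with two-sided words gives $\nu_{\mathcal R}\le C\,da\,d\xi$. ∎

## 7. Ergodicity and exponential tails

We now use the induction hypothesis. Every proper subsystem is mixing and hyperbolic, hence has the K-property [CH, OW].

**Lemma 7.1.** *Every ergodic $\nu$ satisfies $h(\nu)\le\chi(\nu)$. In case of equality, $\nu$ is carried by regular sufficient trajectories and $\nu\ll\mu$.*

*Proof.* We may assume $\chi(\nu)<\infty$. The inequality follows from Propositions 4.1 and 5.1.

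Suppose equality holds. Then $Z$ is empty or at rest, and $h=\chi$ for each cluster. If there is more than one part, each cluster is Liouville distributed, by induction.

The joint entropy of the clusters is then the sum of their entropies. A joining of K-systems with this property is the product joining [Be]. So the positions of the different parts are independent. Two particles from different parts then overlap with positive probability, which is impossible.

Thus there is a single part, and Proposition 6.4 applies. ∎

**Lemma 7.2.** *Let $\Sigma\subset\Omega$ be a piece of analytic hypersurface tangent to the flow. Almost every point of $\Sigma$ has a regular sufficient future or past. It is the future if the characteristic Jacobi field of $\Sigma$ has $Q>0$.*

*Proof.* First, almost every point of a convex front has a sufficient future. Otherwise, condition on the exceptional set and take a limit $\nu$ of time averages. By Lemmas 3.2 and 7.1, almost every ergodic component of $\nu$ is regular and sufficient. Regular sufficient segments form an open set, so this is a contradiction.

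Next consider the characteristic field $(\delta q,\delta v)$ of $\Sigma$, in the symplectic quotient by the flow. If $\delta v\equiv0$, then $\Sigma$ is foliated by flat fronts. Otherwise $Q\ne0$ almost everywhere, and after reversing time if necessary, $Q>0$.

Choose Darboux coordinates in which $\Sigma$ is a hyperplane. Choose a Lagrangian plane that contains the characteristic vector and on which $Q>0$. Its translates foliate $\Sigma$ locally by convex fronts. ∎

We use the local ergodic theorem of Sinai and Chernov [SC, KSS], in the form of [BCST, Theorem 4.4]. Its hypotheses on a semi-dispersing billiard are:

- the singularity sets of finite order are Lipschitz decomposable;
- double singularities and degenerate tangencies form finite unions of submanifolds of codimension at least two;
- almost every outgoing singular state has a regular sufficient future (the Chernov–Sinai ansatz).

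Its conclusion is that a sufficient point whose orbit has at most one singular collision has a neighbourhood in one ergodic component. The proof joins almost any two nearby points by a short chain of stable, unstable and orbit segments. So any function constant along almost all such segments is almost everywhere constant near the point.

Our walls are analytic, so the singularity sets are bounded subanalytic sets. Their Lipschitz decomposition is provided by [K]. The characteristic field of a singular collision has $\delta q=0$ and $\delta v\neq0$ at that collision. Since there are no conjugate points, two singular collisions impose independent conditions. A degenerate tangency means $w=0$, which has codimension two. After a singular collision the characteristic field has $Q>0$, so Lemma 7.2 gives the ansatz.

**Proposition 7.3.** *The measure $\mu$ is ergodic, and so is its lift to any finite cover $\mathbb R^{2N}/\Gamma$.*

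*Proof.* The interior of the phase space is connected, also in the covers. Indeed, one can dilate each group of nearby particles and then move the particles one at a time.

Let $\mathcal F$ be the closed set of interior points with no neighbourhood in one ergodic component. Off $\mathcal F$, the component is a locally constant *label*. We show that $\mathcal F=\emptyset$; the argument is the same in the covers.

By Lemma 7.2 and the local ergodic theorem, $\mathcal F$ meets each analytic hypersurface tangent to the flow in a null set. A closed null subset of a hypersurface does not separate a ball. So no nonempty relatively open part of $\mathcal F$ lies in such a hypersurface.

Call a regular trajectory *plain* if it satisfies these conditions:

- no velocity $v_i$ vanishes;
- no two collisions have parallel normals;
- two colliding particles never have parallel velocities, before or after the collision.

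The other trajectories lie in countably many such hypersurfaces. For the normals, this follows from the absence of conjugate points. By Baire's theorem, plain points are dense in $\mathcal F$.

On a plain trajectory, group the particles into *classes* connected by collisions. We claim that each class is sufficient. All late collisions are clean, so by Lemma 2.2(b) every particle belongs to $\mathsf A$. By Lemma 4.4, a neutral field eventually has the form $\delta q_i=\alpha_iv_i$, with $\alpha_i$ constant on clusters. Going backwards, each collision of $i$ and $j$ preserves this form and forces $\alpha_i=\alpha_j$, because $v_i\nparallel v_j$. This proves the claim.

Suppose $\mathcal F\ne\emptyset$, and choose a plain $x\in\mathcal F$ with the fewest classes. There are at least two, by the local ergodic theorem. Collisions persist under perturbation, so all nearby plain points of $\mathcal F$ have the same classes.

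Consider the *uncoupled* flow, in which the classes ignore each other. By density, no point of $\mathcal F$ near $x$ has a regular uncoupled half-orbit on which two particles overlap.

For any positive speeds of the classes, the uncoupled flow is a product of mixing flows. So almost every orbit brings the centres of two particles from different classes within $r/10$, at arbitrarily large positive and negative times.

It follows that, for each class, almost every small stable leaf, unstable leaf or orbit segment of that class misses $\mathcal F$. The label is constant along these sets. Apply the local ergodic theorem to each class in turn. Near $x$, the label is then almost everywhere a function of the speeds of the classes.

Every vector of speeds occurs at a nearby point outside $\mathcal F$. So this function is locally constant, and $x\notin\mathcal F$. This is a contradiction. ∎

Lemma 3.2 with $m_t=\mu$ gives $h(\mu)\ge\chi(\mu)$. Together with Lemma 7.1 and Proposition 7.3, this proves Theorem 3.1. From now on, the tower is the one built for $\nu=\mu$.

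**Proposition 7.4.** *The return time satisfies $\mu_{\mathcal R}(T>t)\le Ce^{-ct}$.*

*Proof.* By Lemma 3.2 and Theorem 3.1, conditioning $\mu$ on events of probability $e^{-o(t)}$ produces time averages that converge to $\mu$. Hence a shortage of magic words in a window of length $s$ has probability at most $Ce^{-cs}$. The same is therefore true of a failure at $(j,s)$.

Suppose that avoiding $\mathcal R$ during $[0,t]$ has probability $e^{-o(t)}$ along a sequence. Let $m_t$ be the conditioned measures. By Lemma 3.2, they satisfy the hypotheses of Lemma 6.2.

Fix $\eta>0$. Failures with $s>\eta t$ are exponentially unlikely under $\mu$, and so negligible under $m_t$. Failures with $M\le s\le\eta t$ affect a proportion of the collisions that is small when $M$ is large and $\eta$ is small.

The remaining requirements for membership in $\mathcal R$ are finitely many conditions on a finite word. Their frequency converges to its $\mu$-value, which is at least the frequency of $\mathcal R$. So $m_t$ visits $\mathcal R$ with positive frequency, which is a contradiction. ∎

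## 8. The Dolgopyat cancellation estimate

Put $\Psi(\omega^-,\omega^+)=\min_a\big(V_{\omega^-}(a)+U_{\omega^+}(a)\big)$.

**Lemma 8.1.** *For bounded measurable $f,g$ and $|b|\ge1$,*
$$\Big|\int f(\omega^-)g(\omega^+)e^{ib\Psi}\,d\mu_{\mathcal R}\Big|\le C|b|^{-c}|f|_\infty|g|_\infty .$$

*Proof.* Assume $|f|,|g|\le1$. Let $l=\lfloor c_1\log|b|\rfloor$ with $c_1$ small, and let $\delta=|b|^{-1/2}\theta^{-l/4}$.

There are at most $e^{Cn}$ letters with $n$ collisions. By Proposition 7.4, $\sum_g\mu_{\mathcal R}[g]^{1-\eta}<\infty$ for some $\eta>0$. So the sequences of $l$ letters with weight below $\delta^{1/2}$ have total weight at most $C^l\delta^{\eta/2}\le|b|^{-c}$. We discard them.

Fix the last $l$ letters $u^-$ of the past and the first $l$ letters $u^+$ of the future. On this cylinder, $\mu_{\mathcal R}$ is a constant multiple of the product of its one-sided marginals, up to a factor $1+O(\theta^l)$. The function $D^2U+D^2V$ is independent of the sequences, up to $O(\theta^l)$.

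Insert a smooth partition of unity $\phi((a_0-a_*)/\delta)$, with $a_*\in\delta\mathbb Z^d$. Put $z=\nabla U(a_*)+\nabla V(a_*)$, and let $H$ be a fixed value of $D^2U+D^2V$ at $a_*$ on the cylinder. On the support of the cutoff,
$$a_0-a_*=-H^{-1}z+O(\delta\theta^l+\delta^2),$$
$$\Psi=U(a_*)+V(a_*)-\tfrac12z\cdot H^{-1}z+O(\delta^2\theta^l+\delta^3).$$
Dropping all error terms changes the whole integral by $O(\theta^{l/2})$.

We are left with bilinear forms in the variables $\nabla U(a_*)$ and $\nabla V(a_*)$, with convolution kernel
$$\phi(-H^{-1}z/\delta)\,e^{-ibz\cdot H^{-1}z/2}.$$
The Fourier transform of this kernel is bounded by $C|b|^{-d/2}$. By Proposition 6.4, both variables have bounded densities.

Split the range of the first variable into cubes of side $\delta$. The second is then confined to a cube of side $C\delta$. By Plancherel's theorem, each piece is at most
$$C|b|^{-d/2}\delta^d=C\theta^{ld/4}\delta^{2d}.$$

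A nonzero piece corresponds to a $\delta$-cube in the coordinates $(a,\xi)$ that lies within $C\delta$ of the cylinder. By (6.3), the inverses of the mixed derivatives of $S_{u^\pm}$ have norm at most $C\delta^{-1/2}$. So the whole cube consists of states that follow $u^-u^+$ from $B$ to $B$.

The volume of this set of states is at most $C\mu_{\mathcal R}[u^-u^+]$. Summing over cubes and cylinders gives $C\theta^{ld/4}$. ∎

Let $\mathbf U(x)=U_{\omega^+}(a_0)$. The function $\bar T=T-\mathbf U+\mathbf U\circ F$ depends only on $\omega^+$ and is Hölder.

Let $\mathcal L$ be the normalised transfer operator of the one-sided Gibbs measure, and put $\mathcal L_sf=\mathcal L(e^{-s\bar T}f)$. Choose a symbolic metric in which all our Hölder functions are Lipschitz. Set $\|f\|_b=|f|_\infty+\operatorname{Lip}(f)/\max(1,|b|)$.

By Proposition 7.4, $\mathcal L_s$ is analytic for small $|\Re s|$, and bounded uniformly in the norms $\|\cdot\|_{\Im s}$. The operator $\mathcal L$ has a spectral gap, and the usual Lasota–Yorke inequality holds:
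$$\operatorname{Lip}(\mathcal L_{ib}^nf)\le C\big((1+|b|)|f|_\infty+\theta^n\operatorname{Lip}f\big). \tag{8.1}$$

**Proposition 8.2.** *For some $\sigma_0>0$, the operator $(1-\mathcal L_s)^{-1}$ is meromorphic in $\Re s>-\sigma_0$, with only a simple pole at $0$. Away from $0$, its norm grows at most polynomially in $|\Im s|$.*

*Proof.* Write $T_n$ and $\bar T_n$ for Birkhoff sums. Up to $O(\theta^n)$, the quantity $T_n(F^{-n}x)$ equals $V_{\omega^-}(a_0)$ plus a function of $\omega^-$. Hence $\bar T_n(F^{-n}x)$ equals $\Psi(x)$ plus a function of $\omega^-$, with the same error. Also $f(F^{-n}x)$ is a function of $\omega^-$, up to $O(\theta^n\operatorname{Lip}f)$.

Lemma 8.1 and duality now give
$$\|\mathcal L_{ib}^nf\|_{L^1}\le C|b|^{-c}\|f\|_b\qquad(n\ge C\log|b|).$$
Use $|\mathcal L_{ib}^nf|\le\mathcal L^n|f|$, the spectral gap of $\mathcal L$, and (8.1). We obtain $\|\mathcal L_{ib}^n\|_b\le|b|^{-c}$ for large $|b|$ and $n=\lceil C\log|b|\rceil$, with new constants.

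On a disc of fixed radius about $ib$, we have $\|\mathcal L_s^n\|_b\le C^n$. The function $\log\|\mathcal L_s^n\|_b$ is subharmonic. Apply the two constants theorem to the disc slit along a segment of the imaginary axis. It gives $\|\mathcal L_s^n\|_b\le|b|^{-c/2}$ on a smaller disc of fixed radius. This proves the assertion for large $|\Im s|$.

Suppose $\mathcal L_{ib}$ had spectral radius $1$ for some $b\neq0$. By (8.1) it would have an eigenfunction of constant modulus, with eigenvalue of modulus $1$. Its powers would be such eigenfunctions for all multiples of $b$, which is impossible.

Near $s=0$, the leading eigenvalue is $1-s\int T\,d\mu_{\mathcal R}+O(s^2)$. Compactness completes the proof. ∎

## 9. Completing the proofs

*Proof of Theorem 1.1.* Assume $\int f\,d\mu=0$ and $|f|_{C^\alpha},|g|_{C^\alpha}\le1$. Let $\mathcal C(t)=\int f\cdot g\circ\Phi_t\,d\mu$. On $\mathcal R$, put
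$$X=e^{-s\mathbf U}\int_0^Te^{su}f\circ\Phi_u\,du,\qquad Y=e^{s\mathbf U}\int_0^Te^{-su}g\circ\Phi_u\,du .$$
The Laplace transform of $\mathcal C$ is a constant multiple of
$$\sum_{n\ge1}\int X\,e^{-s\bar T_n}\,Y\circ F^n\,d\mu_{\mathcal R},$$
plus a term coming from a single excursion. By Proposition 7.4, that term is bounded and analytic for $\Re s>-\sigma_0$, after decreasing $\sigma_0$.

Suppose two points share the letters $g_{-j},\dots,g_j$. By Lemma 6.3(a), their collision points and collision times during the excursion $g_0$ differ by $O(\theta^j)$. So, for $|\Re s|\le\sigma_0$, we can write $X=\sum_jX_j$. Here $X_j$ depends only on those letters, and
$$|X_j|\le C(1+|s|)\,\theta^{\alpha j}e^{2\sigma_0T}.$$
Decompose $Y=\sum_iY_i$ in the same way.

For $n>i+j$, the corresponding term of the series equals $\int\tilde Y_i\,\mathcal L_s^{\,n-i-j-1}\tilde X_j$, where
$$\tilde X_j=\mathcal L^{2j+1}\big(X_j\circ F^j\cdot e^{-s\bar T_{j+1}\circ F^j}\big),\qquad\tilde Y_i=Y_i\circ F^i\cdot e^{-s\bar T_i}.$$
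The Gibbs property and Proposition 7.4 bound the Lipschitz norm of $\tilde X_j$ by $C(1+|s|)^2\theta^{\alpha j}e^{C\sigma_0j}$. The $L^1$ norm of $\tilde Y_i$ satisfies the analogous bound. The terms with $n\le i+j$ are bounded directly in the same way.

For small $\sigma_0$, we may sum over $i$ and $j$. By Proposition 8.2, the Laplace transform extends meromorphically to $\Re s>-\sigma_0$ with polynomial growth. Its only possible pole is simple and located at $0$. The residue vanishes, by ergodicity and $\int f\,d\mu=0$.

Convolve $\mathcal C$ with a smooth bump of width $\epsilon$, and shift the contour of the inverse transform. The result is $O(\epsilon^{-C}e^{-\sigma_0t/2})$.

The probability of a collision within time $\epsilon$ is $O(\epsilon)$, so $\mathcal C$ is $\alpha$-Hölder. The convolution therefore changes it by $O(\epsilon^\alpha)$. Take $\epsilon=e^{-ct}$ with $c$ small. This proves the theorem and closes the induction. ∎

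*Proof of Corollary 1.2.* During an excursion $g$, the lifted position changes by a vector $z_g\in\mathbb Z^{2N}$, up to a bounded coboundary. This vector has exponential tails, and it has mean zero by time reversal. The invariance principle for Gibbs–Markov maps and their suspensions [MN] gives convergence to Brownian motion.

If the covariance vanished in a direction $\ell\ne0$, then $\ell\cdot z_{g_0}$ would be a Hölder coboundary. Evaluating at the fixed points of the shift gives $\ell\cdot z_g=0$ for every $g$. All $z_g$ would then lie in a proper subgroup $\Gamma\subset\mathbb Z^{2N}$ of finite index. The corresponding cover would not be ergodic, contradicting Proposition 7.3. (This use of covers goes back to Chernov; see [CCL].) ∎
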